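\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thmmain}{Theorem \ref{main}}
\newtheorem*{thmbook}{Theorem \ref{finitebook}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exm}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Bord}{\mathsf{Bord}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BSO}{B\mathrm{SO}}
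\newcommand{\id}{\mathrm{id}}
\newcommand{\hZ}{\widehat Z}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Witt}{Witt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Ground states determine the low-energy TQFT]{Ground states determine the low-energy TQFT in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gapped lattice model provides a space of ground states on each closed spatial manifold, with an action of the mapping class group. Wen proposed that these representations characterize the topological order. We prove this for unitary oriented topological quantum field theories (TQFTs) with a unique ground state on the sphere, in every spacetime dimension $n\ge5$. For odd $n$, the representations determine the TQFT up to isomorphism. For even $n$, they determine it up to an invertible theory built from the Euler characteristic and the signature, which is the best possible. Along the way, we show that a closed oriented manifold of even dimension at least $6$, with finite fundamental group and signature zero, is an open book.
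\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gapped phase of matter is expected to be described at low energy by a topological quantum field theory (TQFT). A Hamiltonian, however, supplies only part of a TQFT: a space of ground states on each closed spatial manifold $M$, and an action of the mapping class group $\MCG(M)$ on it. Traces of this action are the partition functions of mapping tori, and nothing is said about any other spacetime. Wen~\cite{Wen90} proposed that these representations nevertheless characterize the topological order, and Kong--Wen~\cite{KW14} put forward a version of this proposal in all dimensions. Debray~\cite{Deb18} met the same problem when he found a TQFT capturing the ground states of the generalized double semion model. He left open how to pass from mapping tori to general closed manifolds, and to what extent a low-energy TQFT is unique.

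Most work on the question concerns spacetime dimension $3$. There the torus alone is not enough~\cite{MS21} (see also~\cite{LT26}), and Wen--Wen~\cite{WW19} use genus $2$ to separate the simplest counterexamples. For invertible theories, the question reduces to the computation of bordism modulo mapping tori~\cite{KKNO73}. The general uniqueness theorems that we know take the partition functions of \emph{all} closed manifolds as input. These include the theorem of Reutter--Schommer-Pries~\cite{RS22} on finite path integrals and that of McNamara--Wang~\cite{MW26} on unitary theories.

In this paper, we show that mapping tori suffice in all dimensions $n\ge5$. Call a TQFT \emph{simple} if its state space on $S^{n-1}$ is one-dimensional. For even $n$, let $I_{\lambda,\theta}$ be the invertible theory with partition function $\lambda^{\chi}\theta^{\sigma}$, where $\chi$ is the Euler characteristic and $\sigma$ is the signature.

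\begin{thmmain}
Let $n\ge5$, and let $Z$ and $Z'$ be simple unitary oriented $n$-dimensional TQFTs. The following are equivalent.
\begin{enumerate}
\item $Z(M)\cong Z'(M)$ as representations of $\MCG(M)$, for every closed connected $(n-1)$-manifold $M$.
\item Either $n$ is odd and $Z'\cong Z$, or $n$ is even and $Z'\cong Z\otimes I_{\lambda,\theta}$ for some $\lambda>0$ and $\theta\in\mathrm U(1)$.
\end{enumerate}
\end{thmmain}

The isomorphisms in (1) need not be compatible as $M$ varies. The theories need not be extended, nor come from a gauge theory. Thus, if a simple unitary TQFT captures the ground states of a lattice model equivariantly, then up to $I_{\lambda,\theta}$ it is the only one that does.

In \S\ref{prelim}, we fix definitions and reduce the theorem to a comparison of partition functions. In \S\ref{traces}, we enlarge the class of manifolds whose partition functions can be read off from the ground states. A limit of traces on large connected sums gives all open books with spherical binding (\S\ref{sphere}). A diffeomorphism related to the barbell maps of Budney--Gabai~\cite{BG19} then gives all surgeries along spheres in a fiber of a mapping torus (\S\ref{pagesurgery}). For other stabilizations of open books, see~\cite{Qui79,Hsu25}.

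In \S\ref{saturation}, we use unitarity to turn surgeries below the middle dimension into commuting projections. This writes every partition function as a finite sum over manifolds with finite fundamental group, which we call saturated. The ground states determine the contribution of a saturated manifold whenever it is an open book with a suitable page. We are guided by the expectation that higher-dimensional topological orders are finite gauge theories~\cite{LKW18,JF22}, though we do not assume it. The use of surgery follows Kreck~\cite{Kre99} and~\cite{FKN+05,RS22}.

In odd dimensions, every closed manifold is such an open book~\cite{Law78,Qui79}. In even dimensions, Quinn found an obstruction in a group which is hard to compute; see~\cite{MTW26} for a recent discussion. In \S\ref{books}, we show that for finite fundamental groups it carries no information beyond the signature.

\begin{thmbook}
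A closed connected oriented manifold of even dimension $n\ge6$, with finite fundamental group and signature zero, is an open book whose page has only handles of index at most $n/2$.
\end{thmbook}

The simply connected case is due to Winkelnkemper~\cite{Win73} and Quinn. Our proof combines Ranicki's description of the obstruction~\cite{Ran98} with a patching lemma and the detection method of Hambleton--Taylor--Williams~\cite{HTW90}. In \S\ref{conclusion}, we prove Theorem~\ref{main} and discuss its scope.

\section{Unitary TQFTs and their ground states}\label{prelim}

Throughout, $n\ge5$ is the spacetime dimension. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. We write $\overline M$ for $M$ with the opposite orientation, $DH$ for the double of $H$, and $W^\dagger$ for the bordism $W$ with its orientation reversed and its ends exchanged. The signature is zero by convention in dimensions not divisible by $4$.

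\begin{defn}
A \emph{TQFT} is a symmetric monoidal functor $Z\colon\Bord_n\to\Vect_\C$ on the oriented bordism category. It is \emph{unitary} if its state spaces carry positive definite inner products, compatible with tensor products, such that $Z(W^\dagger)=Z(W)^*$. It is \emph{simple} if $\dim Z(S^{n-1})=1$.
\end{defn}

We identify a diffeomorphism $f$ of $M$ with its mapping cylinder. This defines a unitary action of $\MCG(M)$ on $Z(M)$, and $\tr Z(f)$ is the partition function of the mapping torus $M_f$. We say that $Z$ and $Z'$ \emph{have the same ground states} if these representations are isomorphic for all closed connected $M$.

\begin{exm}\label{invertible}
Let $n$ be even, $\lambda>0$ and $\theta\in\mathrm U(1)$. The theory $I_{\lambda,\theta}$ assigns $\C$ to every $M$ and $\lambda^{\chi(W)}\theta^{\sigma(W)}$ to a bordism $W$. It is a functor by Novikov additivity and because $\chi(M)=0$. It is simple and unitary, and mapping class groups act trivially.
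\end{exm}

\begin{lem}\label{basic}
Let $Z$ be simple and unitary. Then $Z(S^n)>0$. Write $\hZ(X)\coloneqq Z(X)/Z(S^n)$ for closed connected $X$, and
\begin{equation}
\zeta_p\coloneqq\hZ(S^p\times S^{n-p}),\qquad 1\le p\le n-1.
\end{equation}
Then $Z(W\#X)=\hZ(X)Z(W)$ for every nonempty bordism $W$. Moreover, $\zeta_p=\zeta_{n-p}>0$ and $\zeta_1=1/Z(S^n)$.
\end{lem}
\begin{proof}
If $Z(D^n)$ vanished, so would $Z$ of the cylinder on $S^{n-1}$. Hence $Z(D^n)$ spans $Z(S^{n-1})$, and $Z(S^n)=\|Z(D^n)\|^2>0$. It follows that $Z(X\setminus\mathring D^n)=\hZ(X)Z(D^n)$, which is the connected sum formula. The vector $Z(S^p\times D^{n-p})$ is nonzero because $S^p\times D^{n-p}$ embeds in $S^n$, and its squared norm is $Z(S^p\times S^{n-p})$. Finally, $Z(S^1\times S^{n-1})=1$.
\end{proof}

The next statement is a case of~\cite[Theorem 1.1]{MW26}. We include a short proof by invariant theory, in the manner of~\cite{Sch08}.

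\begin{prop}\label{reconstruct}
Two unitary TQFTs with the same partition functions on all closed $n$-manifolds are isomorphic.
\end{prop}
\begin{proof}
Evaluating on $M\times S^1$ shows that $\dim Z(M)=\dim Z'(M)$. Identify $Z'(M)$ unitarily with $Z(M)$ for each connected $M$, and let $\mathcal G$ be the compact group $\prod_M\mathrm U(Z(M))$. Fix bordisms $W_1,\dots,W_k$. The $\mathcal G$-orbits of tuples of operators are separated by invariant polynomials in the operators and their adjoints. By the first fundamental theorem of invariant theory, these polynomials are spanned by complete contractions. A complete contraction of the $Z(W_i)$ and $Z(W_i^\dagger)$ is the partition function of a closed manifold, so it has the same value for $Z'$. Thus some element of $\mathcal G$ carries each $Z(W_i)$ to $Z'(W_i)$. By compactness, one element does this for all bordisms, and it is the required isomorphism.
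\end{proof}

From now on, $Z$ and $Z'$ are simple and unitary, and primes mark the quantities attached to $Z'$.

\section{From mapping tori to surgery}\label{traces}

A \emph{page} is a connected $(n-1)$-manifold $P$ with nonempty boundary. Diffeomorphisms of pages are the identity near the boundary, and bordisms between pages are products over a collar of the boundary. For a bordism $F\colon P\to P$, let $\OB(P,F)$ be the closed manifold obtained by gluing the two ends of $F$ together and filling in $\partial P\times D^2$. It is unchanged by cyclic permutation of a composite of bordisms. When $F$ is a diffeomorphism, it is an \emph{open book} with binding $\partial P$.

\subsection{Open books with spherical binding}\label{sphere}

\begin{prop}\label{limit}
Let $M$ be closed and connected, $P=M\setminus\mathring D^{n-1}$, and $f$ a diffeomorphism of $P$. Let $t_g(f)$ be the trace of $f$, extended by the identity, on the state space of $\#^{g+1}(M\#\overline M)$. If $t_0(\id)=0$, then $Z(\OB(P,f))=0$. Otherwise,
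\begin{equation}\label{limitformula}
\hZ(\OB(P,f))=\Bigl(\lim_{g\to\infty}t_g(\id)^{1/2g}\Bigr)\Bigl(\lim_{g\to\infty}\frac{t_g(f)}{t_g(\id)}\Bigr).
\end{equation}
\end{prop}
\begin{proof}
Let $V=Z(S^{n-2}\times S^1)$. Reduction along $S^{n-2}$ gives a unitary two-dimensional TQFT. Hence $V$ is a commutative $*$-algebra with unit $u=Z(S^{n-2}\times D^2)$, and it has an orthogonal basis of self-adjoint idempotents $\epsilon_b$ summing to $u$~\cite{DJ94}. An element of $V$ can be inserted in place of any embedded $S^{n-2}\times D^2$, and parallel insertions multiply.

Let $C$ be $M$ with two open discs removed, regarded as a bordism from $S^{n-2}$ to itself. Put $\Theta=Z(C\times S^1)$ and $w=Z(D^{n-1}\times S^1)$, and let $y_f\in V$ be the vector of the mapping torus of $f\colon P\to P$. Then
\begin{equation}
y_\id=\Theta w,\qquad Z(\OB(P,f))=\ang{u,y_f},\qquad t_g(f)=\ang{(\Theta\Theta^*)^gy_\id,y_f}.
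\end{equation}
We make four observations.
\begin{enumerate}
\item $\ang{\epsilon_a,\Theta\epsilon_b}\ge0$. This number is the partition function of $\partial(C\times D^2)=D(C\times[0,1])$ with $\epsilon_a$ and $\epsilon_b$ inserted along the two components of the binding. Since $\epsilon=\epsilon^*\epsilon$, we may place one copy of each idempotent in each half of the double, which exhibits a squared norm.
\item $|\ang{\epsilon_b,y_f}|\le\ang{\epsilon_b,y_\id}$. Let $v\in Z(DP)$ be the vector of $P\times[0,1]$ with $\epsilon_b$ inserted parallel to $\partial P$. As in (1), $\ang{\epsilon_b,y_f}=\ang{v,Z(f\cup\id)v}$, and $Z(f\cup\id)$ is unitary.
\item $w$ is a positive multiple of a single $\epsilon_{b_0}$. We have $\|w\|^2=\dim Z(S^{n-1})=1$. The product $yw$ is obtained by inserting $y$ along a sphere contained in a ball in $D^{n-1}\times S^1$, so $yw\in\C w$ for all $y\in V$. Positivity follows from (2) with $P=D^{n-1}$.
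\item $\Theta u=\Theta^*u=\mu u$, where $\mu=\hZ(\OB(P,\id))$. The manifold $(C\times S^1)\cup(S^{n-2}\times D^2)$ is obtained from $S^{n-2}\times D^2$ by replacing a neighborhood of a circle $\mathrm{pt}\times S^1$ with $P\times S^1$. This circle lies in a ball, so $\Theta u$ is a multiple of $u$. The same holds for $\Theta^*u$. The multiples agree by adjointness and (1), and pairing with $w$ identifies $\mu$.
\end{enumerate}

If $t_0(\id)=\|y_\id\|^2$ vanishes, then $y_f=0$ by (2). Otherwise $\mu>0$. In the normalized basis $\epsilon_b$, the matrix $\Theta\Theta^*$ is positive semidefinite with nonnegative entries, and $u$ is a strictly positive eigenvector with eigenvalue $\mu^2$. Split this matrix into irreducible blocks $\kappa$. By the Perron--Frobenius theorem, $\mu^{-2g}(\Theta\Theta^*)^g$ converges to the orthogonal projection onto the span of the restrictions $u_\kappa$.

By (1) and (3), any two indices in the support of $\Theta w$ give a positive entry of $\Theta\Theta^*$. So $y_\id$ is supported in a single block $\kappa$, and by (2) so is $y_f$. Therefore
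\begin{equation}
\lim_{g\to\infty}\mu^{-2g}t_g(f)=\frac{\ang{y_\id,u}}{\|u_\kappa\|^2}\,Z(\OB(P,f)).
\end{equation}
The coefficient is positive and independent of $f$, which gives~\eqref{limitformula}.
\end{proof}

\begin{cor}\label{spheres}
Suppose $Z$ and $Z'$ have the same ground states. If $n$ is odd, then $Z(S^n)=Z'(S^n)$. For any $n$, if $Z(S^n)=Z'(S^n)$, then $\zeta_p=\zeta'_p$ for all $p$.
\end{cor}
\begin{proof}
Take $M=S^p\times S^{n-1-p}$ and $f=\id$, with $1\le p\le n-2$. Then
\[\OB(P,\id)=\partial(P\times D^2)=(S^p\times S^{n-p})\#(S^{p+1}\times S^{n-p-1}),\]
so $\zeta_p\zeta_{p+1}=\zeta'_p\zeta'_{p+1}$. Thus equality for one value of $p$ implies equality for all. If $n=2k+1$, then $\zeta_k=\zeta_{k+1}>0$ gives $\zeta_k=\zeta'_k$. In both statements, conclude using $\zeta_1=1/Z(S^n)$.
\end{proof}

\subsection{Surgery in a page}\label{pagesurgery}

Let $x\colon S^p\times D^q\hookrightarrow P$ be a framed sphere in the interior of a page or of a closed $(n-1)$-manifold, so that $p+q=n-1$. Let $W_x$ be the trace of surgery on $x$, and put $E_x\coloneqq W_x^\dagger W_x$. Equivalently, $E_x$ is $P\times[0,1]$ surgered along $x$, placed in the middle level. The next lemma trades $E_x$ for a diffeomorphism.

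\begin{lem}\label{barbell}
Let $P$ be a page, $F\colon P\to P$ a bordism, and $x$ a framed $p$-sphere in $P$ with $1\le p\le n-2$. Form $P^+=P\#(S^p\times S^q)$ in a collar over which $F$ is a product, and let $F^+\colon P^+\to P^+$ be the induced bordism. There is a diffeomorphism $\tau$ of $P^+$ such that
\begin{equation}
\OB(P^+,F^+\tau)\cong\OB(P,FE_x)\#(S^p\times S^{q+1}).
\end{equation}
\end{lem}
\begin{proof}
Shrink the collar so that it misses $x$. Inside it, choose a small framed disc $\Delta\colon D^p\times D^q\hookrightarrow P$ and an arc $\gamma$ from a point of $\Delta(\partial D^p\times0)$ to $\partial P$. Let $\Delta'$ be the framed disc obtained by tubing the interior of $\Delta$ to $x$, away from $\gamma$. When $q=1$, this may require composing $x$ with reflections of both factors, which does not change $E_x$.

The two discs agree on a framed sphere $\alpha\cong S^{p-1}\times D^{q+1}$ around their common boundary, and surgery on $\alpha$ produces $P^+$. Each disc can be shrunk within itself toward the end of $\gamma$. By isotopy extension, there is a diffeomorphism $\phi$ with $\phi\Delta'=\Delta$ which is isotopic to the identity relative to a neighborhood of $\partial P\cup\gamma$. It is the identity on $\alpha$, so it induces a diffeomorphism $\tau$ of $P^+$. Put $X=\OB(P^+,F^+\tau)$.

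In $P^+$, the disc $\Delta$ closes up to a framed $p$-sphere $y$, which meets the belt sphere $S^q$ of the surgery once. Tubing the belt sphere to $\partial P$ along $\gamma$ gives a properly embedded $q$-disc, near which $F^+\tau$ is a product. This disc sweeps out a $(q+1)$-sphere in $X$ with trivial normal bundle. That sphere meets $y$, placed in one page, transversely in one point. Hence $X\cong X_y\#(S^p\times S^{q+1})$, where $X_y$ is the result of surgery on $y$.

It remains to identify $X_y$. We have $W_y\colon P^+\to P$ and $W_yF^+=FW_y$, so
\[X_y=\OB(P^+,F^+\tau W_y^\dagger W_y)=\OB(P,FW_y\tau W_y^\dagger).\]
The handle of $W_y$ cancels the handle attached along $\alpha$. Thus $W_y$ is the complement in $P\times[0,1]$ of a tubular neighborhood of $\Delta\times0$, with the interior of the disc pushed upward. Applying $\phi$ shows that $W_y\tau$ has the same description with $\Delta'$ in place of $\Delta$. Therefore $W_y\tau W_y^\dagger$ is $P\times[-1,1]$ surgered along the framed sphere made of $\Delta$ pushed downward and $\Delta'$ pushed upward. This sphere is the connected sum of $x$ with a trivial framed sphere, so $W_y\tau W_y^\dagger\cong E_x$.
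\end{proof}

\begin{thm}\label{words}
Suppose $Z$ and $Z'$ have the same ground states and $Z(S^n)=Z'(S^n)$. Let $M$ be closed and connected, $f$ a diffeomorphism of $M$, and $x_1,\dots,x_k$ framed spheres in $M$ of dimensions between $1$ and $n-2$. Then
\begin{equation}
\tr Z(fE_{x_1}\cdots E_{x_k})=\tr Z'(fE_{x_1}\cdots E_{x_k}).
\end{equation}
\end{thm}
\begin{proof}
After isotopies, $F=fE_{x_1}\cdots E_{x_k}$ is a product over a disc, so it restricts to $P=M\setminus\mathring D^{n-1}$. The manifold obtained by gluing together the ends of $F\colon M\to M$ is the result of surgery on the binding of $\OB(P,F)$. It is therefore $\OB(P,FE_{x_0})$, where $x_0$ is a sphere parallel to $\partial P$.

Apply Lemma~\ref{barbell} $k+1$ times, each time moving $\tau$ cyclically to the front. After connected sum with products of spheres, our manifold becomes an open book with binding $S^{n-2}$. The two theories agree on this open book by Proposition~\ref{limit}. The products of spheres contribute the same nonzero factors by Corollary~\ref{spheres}.
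\end{proof}

\section{Saturated manifolds}\label{saturation}

\subsection{Surgeries as projections}

Put $r\coloneqq\lfloor n/2\rfloor-1\ge1$. For a connected $n$-manifold $Y$, possibly with boundary, let $FY$ be the homotopy fiber of the stable tangent bundle $Y\to\BSO$. For $1\le j\le r$, let $\Gamma_j(Y)\coloneqq\pi_j(FY)$, written multiplicatively. The group $\Gamma_1(Y)$ surjects onto $\pi_1(Y)$ and acts on each $\Gamma_j(Y)$; the word \emph{invariant} refers to this action. Since $2r+2\le n$, we have the following standard facts about surgery below the middle dimension~\cite[\S1]{Wal99}.
\begin{enumerate}
\item[(S1)] Each $s\in\Gamma_j(Y)$ is represented by a framed sphere $S^j\times D^{n-j}\hookrightarrow Y$, whose isotopy class depends only on the orbit of $s$. Finitely many such spheres can be made disjoint, uniquely up to isotopy. If $Y=M\times[0,1]$, each class is represented by a framed sphere in $M$ times an interval.
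\item[(S2)] If $T$ is a bordism from $Y$ to $Y'$ with handles of index between $1$ and $r+1$, then $\Gamma_j(Y')\cong\Gamma_j(T)$, so there are maps $\iota\colon\Gamma_j(Y)\to\Gamma_j(Y')$. For the surgery $Y'=Y_s$ on $s\in\Gamma_j(Y)$, the map $\iota$ is an isomorphism in degrees below $j$. In degree $j$, it is the quotient by the invariant subgroup generated by $s$.
\item[(S3)] Surgery on $1\in\Gamma_j(Y)$ gives $Y\#(S^{j+1}\times S^{n-j-1})$. If $x$ is the class of $S^j\times\mathrm{pt}$ in $Y\#(S^j\times S^{n-j})$ and $s\in\Gamma_j(Y)$, then $xs^{-1}$ has a representative meeting $\mathrm{pt}\times S^{n-j}$ once, and surgery on it gives back $Y$.
\end{enumerate}

\begin{defn}
Introduce a commuting variable $[s]$ for each $s\in\Gamma_j(Y)$, $1\le j\le r$. For $s_i\in\Gamma_{j_i}(Y)$, define
\begin{equation}
Z(Y;[s_1]\cdots[s_k])\coloneqq\frac{Z(Y_{s_1,\dots,s_k})}{\zeta_{j_1+1}\cdots\zeta_{j_k+1}}\in Z(\partial Y),
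\end{equation}
and extend linearly to define $Z(Y;\Phi)$ for all polynomials $\Phi$.

A \emph{kernel} is a tuple $N=(N_1,\dots,N_r)$ of invariant subgroups $N_j\le\Gamma_j(Y)$. We evaluate $[s]$ on $N$ as $1$ if $s\in N_j$ and $0$ otherwise. Put $m_j\coloneqq\zeta_j\zeta_{j+1}$, and call $N$ \emph{admissible} if $[\Gamma_j(Y):N_j]\le m_j$ for all $j$.
\end{defn}

In a gauge theory, $[s]$ projects onto the fields which are trivial on $s$, and $m_1$ is the order of the gauge group. The next lemma recovers this picture from unitarity alone. For fixed $j$, let $H_m$ be the boundary connected sum of $m$ copies of $S^j\times D^{n-j}$, with core classes $x_1,\dots,x_m\in\Gamma_j(H_m)$. Define
\begin{equation}
\Phi_m\coloneqq\prod_{a<b}\bigl(1-[x_bx_a^{-1}]\bigr),\qquad\nu_m\coloneqq Z(DH_m;\Phi_m)/Z(S^n).
\end{equation}
Thus $\Phi_m$ is the indicator function of the kernels modulo which the $x_a$ are distinct.

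\begin{lem}\label{pigeon}\hfill
\begin{enumerate}
\item Each $m_j$ is a positive integer, and $\nu_m=\zeta_j^m\prod_{i=0}^{m-1}(1-i/m_j)$. In particular, $\nu_{m_j}>0$.
\item $Z(Y;\Phi)$ depends only on the values of $\Phi$ on admissible kernels.
\end{enumerate}
\end{lem}
\begin{proof}
The polynomials $\Phi$ with $Z(Y;\Phi\Psi)=0$ for all $\Psi$ form an ideal. By (S1)--(S3), it contains the relations
\begin{equation}\label{relations}
[1]=1,\qquad[g\cdot s]=[s],\qquad[s][t]=[s][st],
\end{equation}
where $g\in\Gamma_1(Y)$ and $s,t\in\Gamma_j(Y)$. The last holds because $t$ and $st$ have the same image in $Y_s$. These relations imply $[s]^2=[s]$, $[s^{-1}]=[s]$ and $[s][t][st]=[s][t]$, so the characters of the quotient algebra are exactly the kernels. In a commutative algebra generated by idempotents, an element on which all characters vanish is zero. Hence identities may be checked on kernels.

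In particular, $\Phi_{m+1}=\Phi_m\bigl(1-\sum_{a\le m}[x_{m+1}x_a^{-1}]\bigr)$. Since $DH_{m+1}=DH_m\#(S^j\times S^{n-j})$, (S3) gives
\[\nu_{m+1}=\nu_m\bigl(\zeta_j-m/\zeta_{j+1}\bigr)=\nu_m\zeta_j(1-m/m_j).\]
This proves the formula for $\nu_m$.

Every class in $\Gamma_j(H_m)$ is represented in a collar of $\partial H_m$ by a framed sphere in the boundary times an interval. Surgery on such a sphere in one half of $DH_m$ is the same as surgery on its mirror image in the other half. As $\Phi_m$ is idempotent with real coefficients, we obtain
\[Z(DH_m;\Phi_m)=Z(DH_m;\Phi_m^2)=\|Z(H_m;\Phi_m)\|^2\ge0.\]
If $m_j$ were not an integer, some $\nu_m$ would be negative. This proves (1), and also shows that $Z(H_{m_j+1};\Phi_{m_j+1})=0$.

Any $m_j+1$ classes $s_a\in\Gamma_j(Y)$ are the images of the $x_a$ under an embedding $H_{m_j+1}\hookrightarrow Y$. By general position, other surgeries can be performed away from its image. So our ideal also contains $\prod_{a<b}(1-[s_bs_a^{-1}])$. After adding these relations to~\eqref{relations}, the remaining characters are exactly the admissible kernels. This proves (2).
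\end{proof}

\subsection{Reduction to saturated manifolds}

\begin{defn}
A closed connected $n$-manifold $Y$ is \emph{saturated} if $|\Gamma_j(Y)|=m_j$ for $1\le j\le r$. In that case, put
\begin{equation}
e_Y\coloneqq e_1\cdots e_r,\qquad e_j\coloneqq\prod_{1\ne s\in\Gamma_j(Y)}(1-[s]).
\end{equation}
\end{defn}

A saturated manifold has finite fundamental group. The notion depends on $Z$ only through the numbers $\zeta_p$.

\begin{prop}\label{reduce}
Let $X$ be closed and connected. There are finitely many saturated manifolds $X_i$, each bordant to $X$, and real numbers $c_i$, such that
\begin{equation}
Z(X)=\sum_ic_iZ(X_i;e_{X_i}).
\end{equation}
The $X_i$ and $c_i$ depend on $Z$ only through the numbers $\zeta_p$.
\end{prop}
\begin{proof}
We treat $j=1,\dots,r$ in turn. Suppose $|\Gamma_i(X)|=m_i$ for $i<j$, and write $e=e_1\cdots e_{j-1}$. It suffices to express $Z(X;e)$ as a combination of terms $Z(X';ee_j)$, with $X'$ bordant to $X$ and $|\Gamma_i(X')|=m_i$ for $i\le j$.

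Put $m=m_j$ and $Y=X\#DH_m$. This does not change $\Gamma_i$ for $i<j$, and
\[Z(Y;e\Phi_m)=\nu_mZ(X;e),\qquad\nu_m\ne0.\]
The group $\Gamma_j(Y)$ is finitely generated. This is clear for $j=1$. For $j>1$ it follows from Serre's theorem, since $FY$ has finite type and finite fundamental group. Hence there are finitely many invariant subgroups $K\le\Gamma_j(Y)$ of index $m$ modulo which $x_1,\dots,x_m$ are distinct. Each has a finite generating set $S_K$.

If $N$ is admissible and $\Phi_m(N)=1$, then $N_j$ is one of these subgroups, and it contains none of the others. By Lemma~\ref{pigeon},
\[Z(Y;e\Phi_m)=\sum_KZ\Bigl(Y;e\Phi_m\prod_{t\in S_K}[t]\Bigr)=\sum_K\zeta_{j+1}^{-|S_K|}\,Z(Y_K;\iota(e\Phi_m)),\]
where $Y_K$ is the result of surgery on $S_K$. By (S2), the lower groups are unchanged, and $\Gamma_j(Y_K)$ consists of the $m$ distinct images of the $x_a$. So $\iota(e\Phi_m)$ has the same values as $ee_j$ on $Y_K$.
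\end{proof}

On a saturated manifold, further surgeries change the partition function by a factor which is independent of the theory.

\begin{lem}\label{rigid}
Let $Y$ be saturated, and let $T$ be a bordism from $Y$ to $Y'$ with handles of index between $1$ and $r+1$. There is a constant $c\ge0$, depending only on $T$ and the $\zeta_p$, such that
\begin{equation}
Z(Y';\iota e_Y)=c\,Z(Y;e_Y).
\end{equation}
If $T$ retracts onto $Y$ over $\BSO$, then we may take $c>0$.
\end{lem}
\begin{proof}
Order the handles by index, and induct on their number. A retraction $\rho$ over $\BSO$ induces a left inverse $\rho_*$ of $\iota$. So if $\rho$ exists, any handle attached directly to $Y$ has trivial attaching class.

Suppose first that there are $k\ge0$ handles, all of index $r+1$, attached along $t_1,\dots,t_k\in\Gamma_r(Y)$. Then $Z(Y';\iota e_Y)=\zeta_{r+1}^kZ(Y;e_Y[t_1]\cdots[t_k])$. We take $c=\zeta_{r+1}^k$ if all $t_i=1$, and $c=0$ otherwise.

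Now suppose the first handle has index $j\le r$. If $j\ge2$ and its attaching class $t$ is nontrivial, then $\iota e_Y$ contains the factor $1-[\iota t]=0$, and we take $c=0$. Otherwise the handle is trivially attached, and the next level is $Y\#(S^j\times S^{n-j})$. Let $x\in\Gamma_j(Y')$ be the image of the class of $S^j\times\mathrm{pt}$.

If an admissible kernel $N$ of $Y'$ satisfies $(\iota e_Y)(N)=1$, then the $m_j$ elements $\iota s$, for $s\in\Gamma_j(Y)$, are distinct modulo $N_j$. They therefore represent every coset exactly once. By Lemma~\ref{pigeon},
\[Z(Y';\iota e_Y)=\sum_{s\in\Gamma_j(Y)}Z\bigl(Y';\iota e_Y\,[x\,\iota s^{-1}]\bigr)=\zeta_{j+1}^{-1}\sum_{s\in\Gamma_j(Y)}Z(Y'_s;\iota e_Y),\]
where $Y'_s$ is the result of surgery on $x\,\iota s^{-1}$.

Let $T_s$ be $T$ together with the corresponding $(j+1)$-handle. By general position, this handle can be attached immediately after the first one, and by (S3) the two cancel. So $T_s$ has fewer handles than $T$, and by induction we may take $c(T)=\zeta_{j+1}^{-1}\sum_sc(T_s)$. If $\rho$ exists, then for $s=\rho_*x$ it kills the new attaching class, so it extends to $T_s$ over $\BSO$. That term of the sum is positive.
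\end{proof}

\subsection{Saturated open books}

\begin{thm}\label{satbook}
Suppose $Z$ and $Z'$ have the same ground states and $Z(S^n)=Z'(S^n)$. Let $X=\OB(P,f)$ be a saturated open book whose page has only handles of index at most $n/2$. Then $Z(X;e_X)=Z'(X;e_X)$.
\end{thm}
\begin{proof}
By Corollary~\ref{spheres}, the two theories have the same numbers $\zeta_p$. Cut $X$ along two opposite pages into halves $H=P\times[0,1]$ and $\overline H=P\times[-1,0]$. They are glued along $M=DP$ by $g=f\cup\id$, which is the identity on $P\times0$.

Let $P'\subset\operatorname{int}P$ be a slightly shrunken copy of the union of the handles of index at most $r$. Put $H_+=P'\times[\frac13,\frac23]\subset H$, and let $H_-\subset\overline H$ be its mirror image. The complement of $H_+$ in $H$ is a bordism $W\colon\partial H_+\to M$ with only $(r+1)$-handles. The complement of $H_+\sqcup H_-$ in $X$ is $W^\dagger gW$. Let $X^\circ$ be the closed manifold obtained by gluing the two ends of $W^\dagger gW$ together. We compute $Z(X^\circ;\iota e_X)$ in two ways.

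First, attach $P'\times D^1\times D^1$ to $X\times[0,1]$ along $(H_+\sqcup H_-)\times1$. This gives a bordism $T$ from $X$ to $X^\circ$, with one $(i+1)$-handle for each $i$-handle of $P'$. It is obtained by taking the product of $P'$ with an oriented $1$-handle attached to the square $[-1,1]\times[0,1]$. The resulting annulus is parallelizable and retracts onto the square compatibly with the framings. So $T$ retracts onto $X$ over $\BSO$. Lemma~\ref{rigid} gives a single constant $c>0$ with
\begin{equation}\label{sameconstant}
Z(X^\circ;\iota e_X)=cZ(X;e_X),\qquad Z'(X^\circ;\iota e_X)=cZ'(X;e_X).
\end{equation}

Second, $X^\circ$ is also obtained by gluing together the ends of $gWW^\dagger\colon M\to M$. We have $WW^\dagger=E_{\beta_1}\cdots E_{\beta_k}$, where the $\beta_i\subset M$ are the belt spheres of the handles of $W$, of dimension $n-r-2$. The manifold $X$ is built from a collar of $M$ by attaching handles of index at least $n-r-1\ge r+1$. So by (S1), each class in $\Gamma_j(X)$ is represented by a framed sphere in $M$.

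Expanding $e_X$ into monomials therefore writes $Z(X^\circ;\iota e_X)$ as a linear combination of traces of the form in Theorem~\ref{words}, with coefficients depending only on the $\zeta_p$. The left-hand sides in~\eqref{sameconstant} agree, and the theorem follows.
\end{proof}

\section{Open books with finite fundamental group}\label{books}

\subsection{The obstruction}

All $L$-groups below are defined using free modules. For a ring with involution $A$, give $A[z^{\pm1}]$ the involution with $\bar z=z^{-1}$. A square matrix over $A[z^{\pm1}]$ is \emph{Fredholm} if it is injective and its cokernel is finitely generated projective over $A$. Let $\mathcal F^{-1}A[z^{\pm1}]$ be the localization inverting these matrices. We use the following theorem.

\begin{thm}[{Lawson~\cite{Law78}, Quinn~\cite[Theorem 1.1]{Qui79}, Ranicki~\cite[\S\S28--29]{Ran98}}]\label{quinn}
Let $X$ be a closed connected manifold of dimension $n\ge5$ with fundamental group $\pi$. Suppose that $n$ is odd, or that $n$ is even and the symmetric signature $\sigma^*(X)\in L^n(\Z\pi)$ maps to zero in $L^n(\mathcal F^{-1}\Z\pi[z^{\pm1}])$. Then $X$ is an open book whose page has only handles of index at most $n/2$.
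\end{thm}

Quinn calls such decompositions almost canonical. His obstruction lies in a Witt group of asymmetric forms, which Ranicki identifies with the $L$-group above.\footnote{The free and simple versions of this Witt group agree. The asymmetric form $\left(\begin{smallmatrix}0&a\\1&0\end{smallmatrix}\right)\oplus\left(\begin{smallmatrix}0&1\\a^{-1}&0\end{smallmatrix}\right)$ has a simple Lagrangian and also a Lagrangian with torsion $a$, so the torsion of a free Lagrangian can always be corrected.} The goal of this section is the following.

\begin{thm}\label{finitebook}
A closed connected oriented manifold of even dimension $n\ge6$, with finite fundamental group and signature zero, is an open book whose page has only handles of index at most $n/2$.
\end{thm}

Let $\cP\subset\Z[z^{\pm1}]$ consist of the nonzero Laurent polynomials whose highest and lowest coefficients are $\pm1$. Put $\Lambda=\cP^{-1}\Z[z^{\pm1}]$ and $A_\Lambda=A\otimes_\Z\Lambda$. Elements of $\cP$ are Fredholm, so $A[z^{\pm1}]\to\mathcal F^{-1}A[z^{\pm1}]$ factors through $A_\Lambda$. Every nonzero polynomial over $\F_p$ divides some $z^a(z^b-1)$, so $\Lambda/p=\F_p(z)$.

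The units $s=1/(1-z)$ and $\eta=(1-z)/(1+z)$ of $\Lambda$ satisfy
\begin{equation}
s+\bar s=1,\qquad\bar\eta=-\eta.
\end{equation}
The first identity shows that symmetric and quadratic $L$-theory agree over $A_\Lambda$. The second identifies hermitian with skew-hermitian forms. Hence every $L^{2k}(A_\Lambda)$ is isomorphic to the group $\Witt(A)$ of nonsingular hermitian forms on finitely generated free $A_\Lambda$-modules, modulo hyperbolic forms on free modules. If $J$ is a nilpotent ideal stable under the involution, then $\Witt(A)\to\Witt(A/J)$ is injective~\cite{Wal73}.

For a closed $2k$-manifold $X$ with a map to $BG$, let $\sigma_\Lambda(X)\in\Witt(\Z G)$ be the image of the symmetric signature. This is a homomorphism on $\Omega_{2k}(BG)$, natural in $G$.

\begin{defn}
A finite group $G$ is \emph{good} if $\sigma_\Lambda(X)=0$ for every closed even-dimensional $X\to BG$ of signature zero.
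\end{defn}

The trivial group is good, because $L^{2k}(\Z)$ is detected by the signature. So $G$ is good if and only if $\sigma_\Lambda$ vanishes on all the reduced groups $\widetilde\Omega_{2k}(BG)$. By Theorem~\ref{quinn}, it suffices to prove that every finite group is good.

\subsection{A patching lemma}

Over $\Z$, a form which is hyperbolic on both pieces of a conductor square need not be hyperbolic. Over $\Lambda$, the obstruction splits into contributions from $z=0$ and $z=\infty$. Duality exchanges them, and they cancel.

\begin{lem}\label{patch}
Let $A\subset\cM$ be rings with involution which are finitely generated free abelian groups, and suppose $I=p^k\cM\subset A$ for a prime $p$ and some $k\ge1$. Then
\begin{equation}
\Witt(A)\longrightarrow\Witt(\cM)\times\Witt(A/I)
\end{equation}
is injective.
\end{lem}
\begin{proof}
Write $A_0=A/I$, $\cM_0=\cM/I$ and $S=(\cM_0)_\Lambda$. Since $\Lambda$ is flat over $\Z$, the ring $A_\Lambda$ is the pullback of $\cM_\Lambda\twoheadrightarrow S\leftarrow(A_0)_\Lambda$. By Milnor patching~\cite[\S\S2--3]{Mil71}, a matrix $x\in\GL_m(S)$ glues two free modules to a projective $A_\Lambda$-module $L_x$. The map $x\mapsto[L_x]-[A_\Lambda^m]$ embeds
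\[\mathcal D\coloneqq\coker\bigl(K_1(\cM_\Lambda)\oplus K_1((A_0)_\Lambda)\to K_1(S)\bigr)\]
in $K_0(A_\Lambda)$. Duality of modules corresponds to $x\mapsto(x^*)^{-1}$.

\smallskip\noindent\emph{Step 1: $\mathcal D\cong\mathcal D_0\times\mathcal D_\infty$, and duality exchanges the factors.}
For $R=\cM$, $A_0$ or $\cM_0$, expansion at $0$ and $\infty$ gives a map
\[R_\Lambda\to\widehat R\coloneqq R((z))\times R((z^{-1})).\]
Its image is dense for the $z$-adic and $z^{-1}$-adic topologies, since $1/(1+z^N)\to(1,0)$. Call a matrix over $\widehat R$ \emph{near $1$} if its two components are power series in $z$ and $z^{-1}$ with constant term $1$. Such matrices form an open subgroup of $\GL_m(\widehat R)$, and they lift from $\widehat\cM_0$ to $\widehat\cM$.

A matrix over $R_\Lambda$ which is near $1$ has the form $1+f/g$, where $g\in\cP$ is a polynomial with $g(0)=\pm1$, and $f$ has terms only in degrees $1,\dots,\deg g-1$. By lifting the coefficients of $f$, it lifts along $\cM\to\cM_0$, or $A\to A_0$, to a matrix of the same form. Over $A$ or $\cM$, the determinant of $g+f$ acting on column vectors, taken over $\Z[z]$, lies in $\cP$. So every matrix over $R_\Lambda$ which is near $1$ is invertible. Approximating a matrix and its inverse now shows that $\GL_m(R_\Lambda)$ is dense in $\GL_m(\widehat R)$.

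Define $\widehat{\mathcal D}$ like $\mathcal D$, using the rings $\widehat R$. The map $\mathcal D\to\widehat{\mathcal D}$ is onto by density, because matrices near $1$ vanish in $\widehat{\mathcal D}$. Suppose $x\in\GL(S)$ vanishes in $\widehat{\mathcal D}$. Then $x$ is a product of elementary matrices over $\widehat\cM_0$ and images of invertible matrices over $\widehat\cM$ and $\widehat A_0$. Approximate each factor by one of the same kind over the rings $R_\Lambda$. The resulting product differs from $x$ by a matrix over $S$ which is near $1$, and this lifts to $\GL(\cM_\Lambda)$. So $x$ vanishes in $\mathcal D$. Thus $\mathcal D\cong\widehat{\mathcal D}$, which is a product of two factors exchanged by $z\mapsto z^{-1}$.

\smallskip\noindent\emph{Step 2: a form in the kernel is stably hyperbolic on a projective module.}
Write $H(L)$ for the hyperbolic form on $L\oplus L^*$. Let $\varphi$ represent an element of the kernel. After stabilizing, it becomes the standard hyperbolic form of rank $2m$ over both $\cM_\Lambda$ and $(A_0)_\Lambda$. It is thus glued by a unitary matrix $u=\left(\begin{smallmatrix}a&*\\c&*\end{smallmatrix}\right)$ over $S$. We may multiply $u$ on the left by any unitary matrix coming from $\cM_\Lambda$. A skew-hermitian $b$ equals $sb-(sb)^*$, so it has a skew-hermitian lift. Hence the unitary matrices $n_+(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $n_-(b)=\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ lift.

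We claim that $a+bc$ is invertible for some skew-hermitian $b$. This can be checked over $S/p$, a finite-dimensional algebra over $\F_p(z)$, since skew-hermitian matrices lift from $S/p$ to $S$. Artinian rings have stable rank one, so $a+bc$ is invertible for some matrix $b$. Thus its determinant over $\F_p(z)$ is a nonzero polynomial in $b$. By Galois descent, the skew-hermitian matrices are a form of the space of all matrices over the infinite subfield $\F_p(z+z^{-1})$. They are therefore Zariski dense, which proves the claim.

After multiplying by $n_+(b)$, we may assume that $a$ is invertible. Then
\[u=n_-(ca^{-1})\,n_+(b')\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix}\]
with $ca^{-1}$ and $b'$ skew-hermitian. Discarding the first two factors gives $\varphi\cong H(L_a)$.

\smallskip\noindent\emph{Step 3: the projective module can be made free.}
Let $d\in\mathcal D$ be the class of $L_a$. Since $L_a\oplus L_a^*$ is free, $d+d^*=0$. By Step 1, $d=d_0-d_0^*$, where $d_0$ is the component of $d$ in $\mathcal D_0$. Choose a projective module $L$ representing $d_0$. Then $L_a\oplus L^*$ is stably isomorphic to $L\oplus A_\Lambda^m$. As $H(L^*)\cong H(L)$, the forms $\varphi\oplus H(L)$ and $H(L)\oplus H(A_\Lambda^m)$ are stably isomorphic. Adding the hyperbolic form on a complement of $L$ in a free module shows that $\varphi=0$ in $\Witt(A)$.
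\end{proof}

\subsection{Induction on the group}

Call a $p$-group \emph{basic} if it is cyclic, generalized quaternion, dihedral of order at least $16$, or semidihedral. We need the following form of Roquette's theorem.

\begin{thm}[{Roquette~\cite{Roq58}; see~\cite[Chapter 9]{Bou10}}]\label{roquette}
Let $G$ be a finite $p$-group and $V$ a simple $\Q G$-module. There are a subgroup $K\le G$, a basic quotient $B$ of $K$, and a simple $\Q B$-module $V_0$, such that $V\cong\operatorname{Ind}_K^GV_0$ and induction gives an isomorphism $\End_B(V_0)\cong\End_G(V)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{finitebook}]
We show by induction on $|G|$ that every finite group $G$ is good. Let $X\to BG$ be closed, of dimension $2k$ and signature zero.

\smallskip\noindent\emph{Case 1: $G$ is not a $p$-group.}
By the transfer, the finite group $\widetilde\Omega_{2k}(BG)$ is generated by the images of the reduced bordism groups of the Sylow subgroups. These subgroups are good.

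\smallskip\noindent\emph{Case 2: $G$ is a $p$-group which is not basic.}
For each simple $\Q G$-module $V$, choose $K$, $B$ and $V_0$ as in Theorem~\ref{roquette}. Then $|B|<|G|$. Put $d=[G:K]$, and let $\cO_V$ be the image of $\Z B$ in $\End_\Q(V_0)$. The monomial action of $G$ defines a map of rings with involution $\Z G\to M_d(\cO_V)$. It is rationally onto, because both sides span the commutant of $\End_G(V)$ in $\End_\Q(V)$. Thus $\cM=\prod_VM_d(\cO_V)$ is an order in $\Q G$ containing $\Z G$, and so $I=|G|\cM\subset\Z G$.

The augmentation $\Z G/I\to\F_p$ has nilpotent kernel. The image of $\sigma_\Lambda(X)$ in $\Witt(\F_p)$ is zero, since the trivial group is good. So $\sigma_\Lambda(X)$ is represented by a form $\varphi$ of even rank, and it vanishes in $\Witt(\Z G/I)$.

Morita equivalence takes the image of $\varphi$ over $M_d(\cO_V)_\Lambda$ to a form over $(\cO_V)_\Lambda$. This form represents the image of $\sigma_\Lambda(X_K)\in\Witt(\Z B)$, where $X_K\to BB$ is the $d$-fold cover of $X$ associated to $K$. The cover has signature zero and $B$ is good, so the form is stably hyperbolic. As $\varphi$ has even rank, we may stabilize so that the Lagrangians correspond to free $M_d(\cO_V)_\Lambda$-modules, of the same rank for all $V$. Hence $\varphi$ vanishes in $\Witt(\cM)$, and Lemma~\ref{patch} gives $\sigma_\Lambda(X)=0$.

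\smallskip\noindent\emph{Case 3: $G$ is basic and dihedral or semidihedral.}
The mod $2$ cohomology ring of $G$ is, respectively,
\[\F_2[x,y,w]/(xy)\qquad\text{or}\qquad\F_2[x,y,u,v]/(xy,\,x^3,\,xu,\,u^2+y^2v),\]
with $x,y$ of degree $1$ and $w,u,v$ of degrees $2,3,4$~\cite{AM04,EP85}. In both rings $(x)\cap(y)=0$. By the Gysin sequence, restriction to the subgroups $\ker x$ and $\ker y$ is jointly injective. So $H_*(G;\F_2)$ is generated by the images from these two subgroups.

Transfer to a cyclic subgroup of index $2$ shows that $H_{2i}(G;\Z)$ is killed by $2$ for $i>0$. It is therefore the image of the Bockstein, and it too is generated by the images from these subgroups. At the prime $2$, the spectrum $M\mathrm{SO}$ is a wedge of even suspensions of $H\Z_{(2)}$ and suspensions of $H\F_2$~\cite{Wal60}. It follows that $\widetilde\Omega_{2k}(BG)$ is generated by the images from $\ker x$ and $\ker y$, which are good.

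\smallskip\noindent\emph{Case 4: $G$ is cyclic or generalized quaternion.}
Let $\mathbb L$ be the connective symmetric $L$-theory spectrum of $\Z$. Its homotopy groups are $\Z,\Z/2,0,0$ in degrees $0,1,2,3$ modulo $4$. The symmetric signature of $X$ is the image of its fundamental class under the assembly map $H_{2k}(BG;\mathbb L)\to L^{2k}(\Z G)$, and assembly is linear over $L^*(\Z)$~\cite[\S16 and Appendix B]{Ran92}.

We have $H_{2i}(G;\Z)=0$ for $i>0$. So in total degree $2k$, the Atiyah--Hirzebruch spectral sequence has only the terms $L^{2k}(\Z)$ and
\[H_a(G;L^{4i+1}(\Z))=H_a(G;\Z)\otimes\Z/2,\qquad a=2k-4i-1.\]
By Thom's theorem, an odd multiple of each integral homology class is represented by a manifold. Therefore $H_{2k}(BG;\mathbb L)$ is generated by $L^{2k}(\Z)$ and by products of fundamental classes of manifolds with the generators $\delta\in L^{4i+1}(\Z)$.

The class $\delta$ is represented by the skew-symmetric linking form $\ang{1/2}$ on $\Z/2$. Since $\eta\equiv1\pmod2$, over $\Lambda$ this is the boundary of the skew-hermitian form $\ang{2\eta}$. So $\delta$ vanishes in $L^{4i+1}(\Lambda)$, and the products vanish in $\Witt(\Z G)$. Hence $\sigma_\Lambda(X)$ lies in the image of $\Witt(\Z)$. The augmentation is injective on this image and sends $\sigma_\Lambda(X)$ to zero. This completes the induction, and Theorem~\ref{quinn} finishes the proof.
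\end{proof}

\section{Uniqueness of the low-energy TQFT}\label{conclusion}

\begin{thm}\label{main}
Let $n\ge5$, and let $Z$ and $Z'$ be simple unitary oriented $n$-dimensional TQFTs. The following are equivalent.
\begin{enumerate}
\item $Z(M)\cong Z'(M)$ as representations of $\MCG(M)$, for every closed connected $(n-1)$-manifold $M$.
\item Either $n$ is odd and $Z'\cong Z$, or $n$ is even and $Z'\cong Z\otimes I_{\lambda,\theta}$ for some $\lambda>0$ and $\theta\in\mathrm U(1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Example~\ref{invertible} shows that (2) implies (1). Assume (1). If $n$ is odd, then $Z(S^n)=Z'(S^n)$ by Corollary~\ref{spheres}. If $n$ is even, we arrange this by tensoring $Z$ with some $I_{\lambda,1}$. In both cases $\zeta_p=\zeta'_p$ for all $p$.

Let $X$ be closed and connected with signature zero, which is no restriction unless $4\mid n$. Proposition~\ref{reduce} gives
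\[Z(X)=\sum_ic_iZ(X_i;e_{X_i}),\qquad Z'(X)=\sum_ic_iZ'(X_i;e_{X_i}),\]
with the same $c_i$ and $X_i$. Each $X_i$ has finite fundamental group and signature zero. By Theorems~\ref{quinn} and~\ref{finitebook}, it is an open book whose page has only handles of index at most $n/2$. Theorem~\ref{satbook} now gives $Z(X)=Z'(X)$. If $4\nmid n$, we are done by Proposition~\ref{reconstruct}.

Suppose $4\mid n$. For any closed connected $X$, the manifold $X\#\overline X$ has signature zero, so $|Z(X)|=|Z'(X)|$. The manifolds with $Z(X)\ne0$ are closed under connected sum and reversal of orientation, so their signatures form a subgroup of $\Z$. On these manifolds, $\rho(X)=Z'(X)/Z(X)\in\mathrm U(1)$ is multiplicative under connected sum. If $X_1$ and $X_2$ have equal signatures, then $\rho(X_1)\overline{\rho(X_2)}=\rho(X_1\#\overline{X_2})=1$. So $\rho$ is a character of that subgroup, and it extends to a character $\sigma\mapsto\theta^\sigma$ of $\Z$. Thus $Z'$ and $Z\otimes I_{1,\theta}$ have the same partition functions, and Proposition~\ref{reconstruct} applies.
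\end{proof}

Only the characters of the representations entered the proof, so we also obtain the following.

\begin{cor}
For $n\ge5$, a simple unitary oriented TQFT is determined by its partition functions on mapping tori, up to isomorphism when $n$ is odd, and up to the theories $I_{\lambda,\theta}$ when $n$ is even.
\end{cor}

\begin{rem}
Theorem~\ref{main} is a uniqueness statement. It does not assert that a given lattice model has a low-energy TQFT. It concerns theories defined on oriented manifolds, so it does not cover chiral phases requiring a further tangential structure. Nor does it cover unoriented theories, such as the pair in~\cite[\S4.2]{Deb18} which is distinguished by an even-dimensional real projective space. We make no claim for $n=3$ or $n=4$. In dimension $4$, our method meets the failure of Theorem~\ref{quinn}, shown by Kastenholz~\cite{Kas25}.
\end{rem}

\end{document}
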